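\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{NaC}{Notation and Convention}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\LG}{LG}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}
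\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title[Varieties with nef tangent bundles]{Stability conditions on varieties with nef tangent bundles beyond dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Bogomolov-Gieseker type inequality conjecture in arbitrary dimension, with no correction term and no lower bound on the volume. Among varieties with nef tangent bundles, we prove it in dimension at most four, in dimension five with two possible exceptions, and for families of examples in every dimension. We show that it fails in dimension six, for the Lagrangian Grassmannian $\LG(3,6)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and results}
Let $X$ be a smooth complex projective variety of dimension $n$, and let $H,B\in\NS(X)_\bR$ with $H$ ample. For $z$ in the upper half plane $\bH$, put
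\[
Z_z(E):=\int_X e^{-B-zH}\ch(E).
\]
For $n=3$, the Bogomolov-Gieseker (BG) type inequality conjectured by Bayer, Macr\`i and Toda \cite{bmt14} produces stability conditions with central charge $Z_z$ for every $z$, however small the volume is (cf. \cite[Section 8]{bms16}). That inequality is false in general \cite{sch17}. Koseki \cite{kos18} proved it for threefolds with nef tangent bundles, with a restriction on the parameters for the flag threefold.

We ask whether nefness of the tangent bundle is enough in higher dimension. We use the following formulation, modelled on \cite[Conjecture 2.1.2]{bmt14} and \cite[Conjecture 1.1]{li25}. It is a statement about a given triple $(X,H,B)$.

\begin{conj}\label{conj}
There is a continuous family $(\sigma_z)_{z\in\bH}$ of stability conditions on $D^b(X)$ with central charges $Z_z$, for which skyscraper sheaves are semistable of phase $0$ and all line bundles $L$ with $c_1(L)\in B+\bR H$ are semistable.
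\end{conj}

The existence of this family forces sharp BG type inequalities, see Theorem \ref{red}. For example, if $\omega=\alpha H$ and $E$ is $\sigma_{i\alpha}$-semistable of phase $0$, then
\begin{equation}\label{examples}
\ch_3^B(E)\ge\frac{\omega^2}{18}\ch^B_1(E)\quad(n=3),\qquad
\ch_4^B(E)\ge\frac{\omega^2}{12}\ch^B_2(E)\quad(n=4).
\end{equation}
The first is the inequality of \cite{bmt14} for $E[-1]$. Equality holds in the second for suitable shifts of line bundles with $c_1=B$ or $B\pm\omega$.

If $T_X$ is nef, a finite \'etale cover of $X$ is a smooth fibration over an Abelian variety whose fiber $Y$ is a Fano variety \cite{dps94}. We call $Y$ the \emph{Fano fiber}; it may be a point.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety with nef tangent bundle. Assume that its Fano fiber is a product of varieties from the list
\begin{equation}\label{list}
\bP^k,\quad \text{smooth quadrics }Q^k\ (k\ge3),\quad
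\mathrm{Fl}(1,k;k+1)\ (k\ge2),\quad \mathrm{Sp}_4/\text{Borel}.
\end{equation}
Then Conjecture \ref{conj} holds for all $H$ and $B$. Moreover, the $\sigma_z$ have the support property for the full numerical Grothendieck group, and skyscraper sheaves are stable.
\end{thm}

\begin{cor}\label{cor}
These conclusions hold for every smooth projective variety with nef tangent bundle of dimension at most four. They hold in dimension five, except possibly for $\mathrm{Fl}(1,2;4)$ and the adjoint variety of $G_2$.
\end{cor}

Some restriction on the Fano fiber is necessary:

\begin{thm}\label{counter}
For the homogeneous sixfold $X=\LG(3,6)$, Conjecture \ref{conj} is false for every $H$ and $B$.
\end{thm}

\subsection{Relation to existing works}
Stability conditions are now known to exist on all projective varieties, by work of Li \cite{li26} based on the product construction of Liu \cite{liu21}. This was extended to arbitrary fields in \cite{lll26}, and Cheng \cite{che26} proved the full support property. These papers obtain the charges $Z_z$ for all $z$ on powers of an elliptic curve and on products of projective spaces. On a general $X$ they require large volume, and the charge is modified by the Todd class of a normal bundle. We take their construction as our starting point.

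On the side of inequalities, a weak form of the conjecture of \cite{bmt14} is proved for all threefolds in \cite{cf26}. Li, Liu, Perry and Zhao \cite{llpz26} bound $H^{n-3}\ch_3$ of tilt-semistable objects on every variety, up to an error term. Theorem \ref{main} concerns fewer varieties, but it has no error term and involves all of $\ch_0,\dots,\ch_n$.

\subsection{Outline of the proof}
To prove Theorem \ref{main}, we descend stability conditions of large volume along finite morphisms which multiply the polarization. Multiplication maps and toric Frobenius morphisms were used for related purposes in \cite{bms16,bmsz17,kos18}. Following \cite{llpz26}, we use instead the Frobenius morphism in characteristic $p$ and its canonical filtration \cite{sun08}. The main point is that for the varieties (\ref{list}) the descent involves no loss. The Koszul complexes which show this also occur in vanishing theorems for differential operators \cite{sam10}. We then let $p\to\infty$, using a uniform mass-Hom bound in the sense of Halpern-Leistner and Robotis (cf. \cite{lll26}).

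For Theorem \ref{counter}, we follow the dual tautological bundle along a path of stability conditions. Integrality and Serre duality show that it is never destabilized. At the end of the path it violates the BG type inequality.

\subsection{Open problems}
\begin{enumerate}
\item We do not settle the two fivefolds in Corollary \ref{cor}. Thus the first dimension in which nefness of $T_X$ is insufficient is five or six.
\item Our inequalities are stated for Bridgeland semistable objects. We do not identify our hearts with iterated tilts of the category of coherent sheaves.
\end{enumerate}

\subsection{Plan of the paper}
Section \ref{prelim} collects the tools and derives the inequalities from Conjecture \ref{conj}. Theorems \ref{main} and \ref{counter} are proved in Sections \ref{pos} and \ref{neg}, which are independent of each other.

\begin{NaC}
We write $\ch^B=e^{-B}\ch$. The largest and smallest Harder-Narasimhan (HN) phases of $E$ are $\phi^\pm(E)$, and its mass is $m(E)$. Stability conditions are numerical, and those in one family satisfy the support property for one fixed lattice. For $z\in\bH$ we take $\arg(-z)\in(-\pi,0)$.
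\end{NaC}

\section{Preliminaries}\label{prelim}

\subsection{Bridgeland stability conditions}
We use the following standard facts.
\begin{itemize}
\item The map $\sigma=(Z,\mcP)\mapsto Z$ is a local homeomorphism. If $|Z'-Z|<\epsilon|Z|$ on semistable objects, with $\epsilon$ small, then $Z'$ lifts, and phases and logarithms of masses change by $O(\epsilon)$ \cite[Section 7]{bri07}.
\item If a quadratic form is non-negative on $\sigma$-semistable objects, then every path of charges starting at $Z$, on whose kernels it is negative definite, lifts \cite[Proposition A.5]{bms16}.
\item Walls for objects of bounded mass are locally finite \cite[Section 9]{bri08}. Stability is open. Semistability is closed, and so is the existence of a semistable object of a given class. Along a real analytic path, the HN filtration of an object is piecewise constant.
\item Mass is subadditive in exact triangles \cite{ike21}.
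\end{itemize}

We call a perfect complex $V$ \emph{positive} for $\sigma$ if $V\otimes\mcP(\ge\phi)\subset\mcP(\ge\phi)$ for all $\phi$. Positivity is preserved by extensions, direct summands, tensor products and $[1]$.

\begin{prop}[{\cite{pol07}, \cite{li26}, \cite[Section 3]{lll26}}]\label{induce}
Let $f\colon X_1\to X_2$ be a finite morphism of smooth projective varieties over an algebraically closed field.
\begin{enumerate}
\item If $f_*\mcO_{X_1}$ is positive for a stability condition $(Z,\mcP)$ on $X_2$, then $(Z\circ f_*,(f_*)^{-1}\mcP)$ is a stability condition on $X_1$.
\item If $f$ is surjective and a stability condition $(Z,\mcP)$ on $X_1$ satisfies $f^*f_*\mcP(\phi)\subset\mcP(\le\phi)$ for all $\phi$, then $(Z\circ f^*,(f^*)^{-1}\mcP)$ is a stability condition on $X_2$.
\item An Abelian variety acting on $X_1$, or acting by tensor product with a family of line bundles, fixes every stability condition on $X_1$.
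\end{enumerate}
\end{prop}

In (2) we say that the stability condition \emph{descends}. Part (3) is \cite[Theorem 3.5.1]{pol07}; its proof, by the open heart property, does not use the characteristic.

\subsection{Bogomolov-Gieseker type inequalities}
We need versions for stability conditions of the classical theorems of Laguerre and Grace-Walsh-Szeg\H{o} on zeros of polynomials.

\begin{lem}\label{lag}
Let $(\sigma_z)_{z\in\bH}$ be a continuous family of stability conditions whose charges $Z_z$ are polynomial in $z$ of degree at most $k$.
\begin{enumerate}
\item For $E\ne0$, the functions $\phi_z^+(E)$ and $-\phi^-_z(E)$ are subharmonic.
\item If $E$ is $\sigma_z$-semistable, then $v:=\partial_zZ_z(E)/Z_z(E)$ satisfies $|k-2i\,\Im(z)v|\le k$. In particular $\Im v\le0$ and $|v|\le k/\Im z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) At a point $z_0$, choose a stable $S$ of phase $\phi^+(E)$ with $\Hom(S,E)\neq0$. Near $z_0$ the harmonic function $\phi_z(S)$ is at most $\phi_z^+(E)$, with equality at $z_0$. This gives the sub-mean value property. The case of $\phi^-$ is dual.

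(2) We first prove a maximum principle. Consider stability conditions with holomorphic charges $Q_\xi$ near the disc $|\xi|\le1$. Let $W_\xi$ be holomorphic charges on the same lattice with $|W_\xi|=|Q_\xi|$ for $|\xi|=1$. We claim that $|W_\xi(E)|\le|Q_\xi(E)|$ if $|\xi|\le1$ and $E$ is semistable at $\xi$. On such pairs consider
\[
\psi(\xi,E)=\log|W_\xi(E)/Q_\xi(E)|-\epsilon\log|Q_\xi(E)|+\epsilon|\xi|^2.
\]
By the support property, a superlevel set involves only finitely many classes. So $\psi$, if not identically $-\infty$, attains its maximum. Replacing $E$ by a suitable stable factor does not decrease $\psi$, so we may assume that $E$ is stable at the maximum, and hence nearby. Since $\psi(-,E)$ has positive Laplacian, the maximum lies on $|\xi|=1$. There $\psi\le C\epsilon$. Letting $\epsilon\to0$ proves the claim.

It suffices to prove (2) for $E$ stable at $z_0$. For $|u|<1$ put
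\[
P_u=(1-u)^kZ_{(z_0-\bar z_0u)/(1-u)}.
\]
These are the charges of a family of stability conditions, and they are polynomial in $u$ of degree at most $k$. For $|c|<1/2$ apply the claim to $Q_\xi=P_{c(1-\xi)}$ and $W_\xi=\xi^k\overline{Q_{1/\bar\xi}}$. We get $\xi^k|Q_{1/\xi}(E)|\le|Q_\xi(E)|$ for real $\xi<1$ near $1$. Differentiation at $\xi=1$ gives $\Re(-cP'_0(E)/P_0(E))\le k/2$. As $c$ is arbitrary, $|P_0'(E)|\le k|P_0(E)|$. This is the assertion.
\end{proof}

For polynomials in $x$ of degree at most $n$, define a bilinear pairing by
\[
\pr{E}{x^j}:=j!\,H^{n-j}\ch^B_j(E)/H^n.
\]
Then $Z_z$ is a fixed positive multiple of $\pr{-}{(x-z)^n}$. A line bundle with $c_1(L)=B+tH$ has $\pr{L}{f}=f(t)$.

Let $\mathcal V$ be the set of complex polynomials of degree $n$ with all zeros in $\bH$. We regard $\infty$ as a zero of a polynomial of degree $n-1$. For a real $f$ with $n$ distinct zeros in $\bR\cup\{\infty\}$, put $f_t=f/(x-t)$ for each finite zero $t$, and $f_\infty=-xf$ if $\infty$ is a zero. By the Hermite-Biehler theorem, the real $g$ with $g+if\in\mathcal V$ form the convex cone
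\[
C_f=\bR f+\textstyle\sum_t\bR_{>0}f_t,
\]
and $g\in\pm C_f$ if and only if the zeros of $f$ and $g$ strictly alternate. In that case we say that $f$ and $g$ \emph{interlace}.

\begin{thm}\label{red}
Assume Conjecture \ref{conj} for $(X,H,B)$.
\begin{enumerate}
\item The family extends to a continuous family $(\sigma_F)_{F\in\mathcal V}$, defined up to even shift, with charges $\pr{-}{F}$.
\item The categories $\mcP(0)$ and $\mcP(0,1)$ of $\sigma_{g+if}$ are independent of $g\in C_f$. We denote them by $\mcP_f(0)$ and $\mcP_f(0,1)$. For $E\in\mcP_f(0)$ we have
\begin{equation}\label{bg}
\pr{E}{f_t}\ge0\quad\text{for every zero $t$ of $f$}.
\end{equation}
\item If $S$ is semistable for one $\sigma_F$, and $\pr{S}{-}$ is proportional to evaluation at $t\in\bR$, then $S$ is semistable for every $\sigma_F$. A line bundle with $c_1=B+tH$ is $\sigma_F$-stable of phase $\theta(t)$, where $\theta$ is a continuous branch of $\frac1\pi\arg F$ on $\bR$.
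\end{enumerate}
\end{thm}

Note that $\theta$ is increasing, has total variation $n$, and for $F=g+if$ takes integer values exactly at the zeros of $f$. Taking $H=\omega$, $F=(x-i)^n$ and $t=\infty$ in (\ref{bg}) gives (\ref{examples}).

\begin{proof}
(1) Suppose that the family is constructed for $F=(x-z)^k\prod_{j=1}^{n-k}(x-w_j)$, for all $z,w_j\in\bH$. Let $Z$ be its charge, and let $W$ be the charge obtained by replacing one factor $x-z$ by $x-\bar z$. Lemma \ref{lag} (2) says that $|W|\le|Z|$ on semistable objects. These also satisfy $\|\cdot\|^2\le C|Z|^2$, so the quadratic form
\[
(1+C\epsilon)|Z|^2-|W|^2-\epsilon\|\cdot\|^2
\]
is non-negative on them. It is negative definite on $\ker(Z+\lambda W)$ when $(1+C\epsilon)|\lambda|^2\le1$. Hence we can deform to $Z+\lambda W$ for all $|\lambda|<1$. Up to a scalar, this replaces one factor $x-z$ by $x-w$ with $w\in\bH$ arbitrary. Uniqueness of path lifting gives continuity in all parameters. By induction we get a family over $\bH^n$. It is symmetric, again by uniqueness of lifting, and rescaling gives the family over $\mathcal V$.

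(2) Let $\sigma,\sigma'$ be close and have the same $\Im Z$, and let $E\in\mcP(0)$. Suppose that the part $E'\to E$ of positive phase in the $\sigma'$-HN filtration is non-zero. It has small phases, so $\Im Z(E')>0$. The triangle $(E/E')[-1]\to E'\to E$ shows that its $\sigma$-phases lie in $(-1,0]$, a contradiction. Since $\Im Z(E)=0$, we conclude $E\in\mcP'(0)$. Thus $\mcP(0)$ is constant on $C_f$. So is $\mcP(0,1)$, since $\phi^\pm$ are continuous and can reach an integer only if there is a non-zero morphism from $\mcP(1)$ or to $\mcP(0)$. Finally a non-zero $E\in\mcP_f(0)$ has $\pr{E}{g}>0$ for all $g\in C_f$, which gives (\ref{bg}).

(3) After rescaling $F$ we have $S\in\mcP_f(0)$ with $f(t)=0$. Then $\pr{S}{f_{t'}}=0$ for all zeros $t'\ne t$. By (\ref{bg}) the same holds for the stable factors of $S$, so their functionals are positive multiples of $\pr{S}{-}$. Hence semistability of $S$ is open as well as closed, and $S$ is stable if it has rank one.

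For a line bundle $L$, the non-zero maps $L\to\mcO_x\to L[n]$ give $\phi_z(L)\in[-n,0]$. The difference $\phi_z(L)-\frac n\pi\arg(t-z)$ is a constant even integer, so it is zero. The phase formula for general $F$ follows by continuity.
\end{proof}

\subsection{Products of projective spaces}
Let $\bP=\prod_{j=1}^r\bP^{N_j}$ over an algebraically closed field. Let $h_j$ be the hyperplane classes, $N=\sum N_j$, and $\zeta h=\sum\zeta_jh_j$.

\begin{thm}[\cite{li26,lll26,che26}]\label{ambient}
There is a continuous family $(\sigma^\bP_\zeta)_{\zeta\in\bH^r}$ of stability conditions with charges $Z^\bP_\zeta=\int_\bP e^{-\zeta h}\ch$. Skyscraper sheaves are semistable of phase $0$, and $\mcO(k)$, $k\in\bZ^r$, is semistable of phase $\frac1\pi\sum N_j\arg(k_j-\zeta_j)$.
\end{thm}

The family is constructed in \cite[Theorem 5.6]{lll26} for $r=1$, and in \cite[Proposition 4.3 and its proof]{che26} for $r=2$. The construction, by descent from the $N$-th power of an elliptic curve one block at a time, is the same for all $r$. On that power, skyscraper sheaves are stable for every stability condition \cite[Theorem 4.1]{lll26}. So are line bundles, which are their images under autoequivalences. This gives the semistability assertions, and the phases are found as in Theorem \ref{red} (3).

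For $t\in(\bR\setminus\bZ)^r$, let $\mcB_t$ consist of the objects $E$ for which $\RHom(\mcO(k),E)$ is concentrated in degree $0$ whenever $t_j<k_j<t_j+N_j+1$ for all $j$.

\begin{lem}\label{est}
The following hold, with constants independent of the field.
\begin{enumerate}
\item For $\zeta$ near $t$ we have $\mcP_\zeta(-\frac12,\frac12]=\mcB_t$. The phases of its objects tend to $0$ as $\zeta\to t$.
\item The family is equivariant under $\Aut(\bP)$, and $\otimes\mcO(k)$ takes $\sigma^\bP_\zeta$ to $\sigma^\bP_{\zeta+k}$.
\item The functions $\phi^\pm_\zeta(E)$ and $\log m_\zeta(E)$ are uniformly Lipschitz for the hyperbolic metric on $\bH^r$. Phases are non-increasing in $\Re\zeta_j$, and masses are non-decreasing in $\Im\zeta_j$. For each multi-index $\alpha$,
\[
|\partial^\alpha Z^\bP_\zeta(E)|\le C(\Im\zeta)^{-\alpha}m_\zeta(E).
\]
\item Sheaves have phases in $[-N,0]$, and $H^l(E)=0$ unless $-\phi^+(E)-N\le l\le-\phi^-(E)+N$. If $\Im\zeta_j\ge1$ and $|\Re\zeta_j|\le K\Im\zeta_j$ for all $j$, then $\sum_lh^l(E)\le C_Km_\zeta(E)$.
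\end{enumerate}
\end{lem}

\begin{proof}
(1) For $k$ in the given range, the phases of $\mcO(k)$ and $\mcO(k)\otimes\omega_\bP[N]$ tend to $0$. If $E$ is semistable and $\Hom(\mcO(k),E[l])\ne0$, Serre duality forces $\phi(E)+l$ to be close to $0$. These $\mcO(k)$ generate $D^b(\bP)$, so (1) follows.

(2) By (1), the properties in Theorem \ref{ambient} determine the family uniquely.

(3) Apply Lemma \ref{lag} (2) in each variable to the HN factors, and integrate along analytic paths. This gives the first two assertions. In particular $|Z^\bP_{\zeta'}(E)|\le Cm_\zeta(E)$ when $|\zeta'_j-\zeta_j|\le\Im\zeta_j/2$ for all $j$. Now use Cauchy's estimate.

(4) Comparing with skyscraper sheaves shows $\mcP(>0)\subset D^{\le-1}$ and $\mcP(<-N)\subset D^{\ge1}$. This gives the first assertion, and Serre duality gives the second. Fix $\zeta^0$ near $(-\frac12,\dots,-\frac12)$. By (1), a $\sigma^\bP_{\zeta^0}$-semistable object has $\sum h^l=|\chi|$. This is at most $Cm_{\zeta^0}$ by (3), since $\chi$ is a linear combination of the $\partial^\alpha Z^\bP_{\zeta^0}$. Finally $m_{\zeta^0}\le C_Km_\zeta$ by (3).
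\end{proof}

\subsection{Varieties with nef tangent bundles}
Let $T_X$ be nef. By \cite{dps94} and \cite{cao19} (see also \cite[Theorem A]{wan22}), a finite \'etale cover of $X$ is the flat $Y$-bundle over its Albanese variety $A$ associated with a representation $\pi_1(A)\to\Aut(Y)$.

Assume that $Y$ is homogeneous. After shrinking $\pi_1(A)$, the image lies in a connected commutative group, hence in a Borel subgroup $\mathsf B\subset\Aut^0(Y)$. Taking a Galois closure as in \cite{kos18}, we obtain an \'etale Galois cover
\begin{equation}\label{structure}
X'=\mathcal E\times^{\mathsf B}Y\longrightarrow X
\end{equation}
with group $\Gamma$. Here $\mathcal E$ is a $\mathsf B$-torsor over $A$ whose associated line bundles lie in $\Pic^0(A)$.

Fano varieties with nef tangent bundles of dimension at most five are homogeneous, by work of Campana-Peternell, Mok, Hwang, Watanabe and Kanemitsu; see \cite{cp91,kan17} and the references in the latter. The homogeneous ones which are not products are those in (\ref{list}) and the two fivefolds in Corollary \ref{cor}. So the corollary follows from Theorem \ref{main}.

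The list (\ref{list}) enters through the following property.

\begin{lem}\label{normal}
Let $Y$ be a product of varieties in (\ref{list}). Embed it in a product of projective spaces by the generators of its monoid of nef line bundles. Then its normal bundle is an iterated extension of nef line bundles.
\end{lem}

\begin{proof}
For a quadric the normal bundle is $\mcO(2)$, and for $\mathrm{Fl}(1,k;k+1)\subset\bP^k\times\bP^k$ it is $\mcO(1,1)$. The variety of isotropic flags $\ell\subset U\subset\bC^4$ is cut out in $\bP^3\times Q^3$ by the map $\ell\to\bC^4/U=U^*$. Its normal bundle there is $\ell^*\otimes U^*$, which is an extension of $\mcO(2,0)$ by $\mcO(0,1)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pos}

\subsection{Reduction to positive characteristic}
We work on the cover (\ref{structure}) and keep the letters $H,B$ for the pullbacks. Put $g=\dim A$, $d=\dim Y$ and $W=A\times Y$.

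Using linearized line bundles on $Y$, we have $\NS(X')_\bQ=\NS(A)_\bQ\oplus\Pic(Y)_\bQ$. Both components of $H$ are ample: restrict to a fiber, and to the section given by a $\mathsf B$-fixed point. Choose very ample line bundles $h_1,\dots,h_e$ on $A$ which span $\NS(A)_\bR$, are permuted by the linear parts of the action of $\Gamma$, and have the first component of $H$ as a positive combination. Let $h_{e+1},\dots,h_r$ be the generators in Lemma \ref{normal}. Then $H=\eta h$ with $\eta\in\bR^r_{>0}$. The complete linear systems $|h_j|$ give an embedding $\iota\colon W\to\bP$. By Lemma \ref{normal}, the Todd classes of $X'$ and of the normal bundle $N_\iota$ are polynomials in the $h_j$.

Spread out these data over a finitely generated ring $R\subset\bC$, using the split form of $Y$. We enlarge $R$ when finitely many further data occur. Until Subsection \ref{concl} we work over $k_s=\overline{\mathbb F}_p$, at a closed point $s\in\operatorname{Spec}R$ with $p$ large. \emph{All constants are independent of $s$.}

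Over $k_s$, the torsor $[m]^*\mathcal E$ is trivial for sufficiently divisible $m$. Indeed, $\Pic^0(A)(k_s)$ is torsion, so after a pullback the structure group is unipotent. Further pullbacks trivialize the torsor step by step, because $[p]^*$ kills $H^1(\mcO_A)$. Take such an $m$ divisible by $p!$. Base change along $[m]$ gives an $A[m]$-torsor $\rho\colon W\to X'$.

Let $\Fr\colon W\to W$ be the identity of $A$ times the $k_s$-linear Frobenius of $Y$, and put $\Pi=\rho\circ\Fr$. It has degree $m^{2g}p^d$. On coordinates, $\Pi^*$ multiplies $\zeta_j$ by $m^2$ for $j\le e$, and by $p$ for $j>e$.

\subsection{Frobenius descent}

\begin{prop}\label{descent}
There is a constant $a_0$ such that, if $\Im\zeta_j\ge a_0$ for all $j$, then $\sigma^\bP_\zeta$ induces via $\iota_*$ a stability condition $\sigma^W_\zeta$ on $W$, and $\sigma^W_\zeta$ descends along $\Pi$.
\end{prop}

\begin{proof}
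By Lemma \ref{est} (2) and (3), $\mcO(k)$ is positive if all $k_j\ge0$. For any fixed $k$, the object $\mcO(k)[1]$ is positive once $a_0$ is large. A fixed sheaf $V$ is a summand of a long enough truncation of a left resolution by sums of the $\mcO(k)$. Hence $V[1]$ is positive once $a_0$ is large. Taking for $V$ the ideal of $W$, we see that $\iota_*\mcO_W$ is positive. So $\sigma^W_\zeta$ exists by Proposition \ref{induce} (1). The same positivity statements hold on $W$, by the projection formula.

Let $T$ be the pullback of $T_Y$. It is the quotient of a trivial bundle $V_0$ by a subbundle $V_1$. Thus $\Sym^lT$ is an iterated extension of the objects $\Sym^{l-j}V_0\otimes\bigwedge^jV_1[j]$. Only finitely many bundles $\bigwedge^jV_1$ occur. Therefore one choice of $a_0$ makes $\Sym^lT$ positive for every $l$.

Next, $\Fr^*T[1]$ is positive. Indeed, by the normal bundle sequence, the Euler sequence and Lemma \ref{normal}, $T[1]$ is an iterated extension of objects $\mcO(k)[j]$ with $k\ge0$ and $j\ge0$. This description survives $\Fr^*$. For $p>d$ it follows that $\Fr^*\bigwedge^jT[j]$ is positive, as a summand of $(\Fr^*T[1])^{\otimes j}$.

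The left adjoint of $\Fr^*\Fr_*$ is the tensor product with the bimodule $\mathcal End_{\mcO'}(\mcO_W)$, where $\mcO'\subset\mcO_W$ is the structure sheaf of the target of $\Fr$. Filter this bimodule by the order of differential operators. It is locally free on the $\partial^\alpha$ with all $\alpha_j<p$. So the associated graded algebra is the quotient of $\Sym T$ by the ideal generated by $\Fr^*T\subset\Sym^pT$. Its degree $l$ part has a Koszul resolution whose term in degree $-j$ is
\[
\Sym^{l-pj}T\otimes\Fr^*\textstyle\bigwedge^jT.
\]
Hence every graded piece is positive. The left adjoint therefore preserves $\mcP(>\phi)$, and $\Fr^*\Fr_*$ preserves $\mcP(\le\phi)$. By Proposition \ref{induce} (2), $\sigma^W_\zeta$ descends along $\Fr$.

By Proposition \ref{induce} (3) and Lemma \ref{est} (2), $\sigma^W_\zeta$ is invariant under translations of $A$ and under $\Aut^0(Y)$. So is its descent, since $\Fr$ intertwines the action of this group with itself through a bijection on $k_s$-points. The points $a\in A[m](k_s)$ act on $W$ through this group, as $\mathsf B$ is affine. The object $\rho^*\rho_*E$ is an iterated extension of the $a^*E$. So we can descend further along $\rho$.
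\end{proof}

Let $\zeta$ range over a fixed compact subset of $\bH^r$, and let $p$ be large. Denote by $\tau'_\zeta$ the descent of $\sigma^W_{\Pi^*\zeta}$, with its charge divided by $\deg\Pi$. Skyscraper sheaves are semistable of phase $0$. The Lipschitz bounds of Lemma \ref{est} (3) hold for $\tau'_\zeta$, because $\Pi^*$ is a hyperbolic isometry. There are also two symmetries.

\begin{itemize}
\item[(a)] A fixed line bundle $L$ on $X'$ has class $\mu h$ with $\mu\in\bQ^e\times\bZ^{r-e}$. For large $p$, $\Pi^*L$ differs from $\mcO(\Pi^*\mu)$ by an element of $\Pic^0(A)$. Hence $\otimes L$ takes $\tau'_\zeta$ to $\tau'_{\zeta+\mu}$.
\item[(b)] An element $\gamma\in\Gamma$ acts on $A$ by an affine map, which lifts along $[m]$ with the same linear part. So $\gamma$ lifts to $W$, and the lift is a product of automorphisms of $A$ and $Y$. It lifts further through $\Fr$, and up to a translation it permutes the $h_j$. Hence $\gamma$ takes $\tau'_\zeta$ to $\tau'_{\zeta'}$, where $\zeta'$ is a permutation of $\zeta$.
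\end{itemize}

Write $\td(N_\iota)=\Theta(h)$, where $\Theta$ is a polynomial with constant term $1$. By Grothendieck-Riemann-Roch, $\Theta(-\partial)Z^\bP_\zeta(\iota_*E)=\int_We^{-\zeta h}\ch(E)$. Apply Lemma \ref{est} (3) at $\Pi^*\zeta$. On $\tau'_\zeta$-semistable objects, the charge
\[
Z_\zeta:=\int_{X'}e^{-\zeta h}\ch
\]
then differs from that of $\tau'_\zeta$ by a relative error $O(1/p)$. So $\tau'_\zeta$ deforms to a stability condition $\tau_\zeta$ with charge exactly $Z_\zeta$. Phases and logarithms of masses change by $O(1/p)$.

\subsection{Uniform bounds}
Fix a very ample $M$ on $X'$ and the generator $\mcG=\bigoplus_{k=0}^nM^{-k}$.

\begin{prop}\label{uniform}
The stability conditions $\tau_\zeta$ have the following properties.
\begin{enumerate}
\item For each $E$ there is $P\in\Pic^0(A)$ such that $\RHom(\mcG,E\otimes P)$ has total dimension at most $Cm(E)$, and lies in degrees between $-\phi^+(E)-C$ and $-\phi^-(E)+C$.
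\item If $\zeta=z\eta$, then $\phi^\pm(\mcO_{X'})=\frac n\pi\arg(-z)+O(1/p)$.
\item The mass and the phases of $\mcG$ are bounded.
\end{enumerate}
\end{prop}

\begin{proof}
We may use $\tau'_\zeta$ in place of $\tau_\zeta$.

(1) The bundle $[m]_*\mcO_A$ is the Fourier-Mukai transform of $\mcO_{\hat A[m]}$. Given $E'\in D^b(X')$, the transform of its direct image on $A$ has locally free cohomology sheaves near a general translate of $\hat A[m]$. So for general $P$,
\begin{equation}\label{ab}
h^l(W,\rho^*(E'\otimes P))=m^{2g}h^l(X',E'\otimes P).
\end{equation}

Let $L=\mcO_Y(\lfloor\epsilon p\rfloor\sum_{j>e}h_j)$ for a small constant $\epsilon>0$. Its weight lies in the lowest alcove, so $H^0(L)$ is a simple module for the simply connected group acting on $Y$ \cite[II.5.6]{jan03}. Also $h^0(L)\ge cp^d$ with $c>0$. By duality, $\Hom(\Fr_*L,\mcO_Y)=H^0(L^{-1}\otimes\omega_Y^{1-p})$. Its pairing with $H^0(L)$ is invariant. It is non-zero, because $Y$ is Frobenius split and multiplication of sections of nef line bundles on $Y$ is surjective \cite[Chapters 2 and 3]{bk05}. By simplicity, the pairing has no kernel in $H^0(L)$. So $H^0(L)\otimes\mcO_Y$ is a direct summand of $\Fr_*L$.

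Together with (\ref{ab}), this gives for general $P$ and $0\le k\le n$
\[
h^l(X',E\otimes M^k\otimes P)\le\frac{C}{\deg\Pi}\,h^l\bigl(W,\Pi^*(E\otimes M^k\otimes P)\otimes L\bigr).
\]
Tensoring $\Pi^*E$ with $\Pi^*(M^k\otimes P)\otimes L$ shifts each coordinate of $\Pi^*\zeta$ by at most a constant times its imaginary part. Lemma \ref{est} (4) at the shifted parameter now proves (1).

(2) Write $\eta=(\eta_A,\eta_Y)$. For $(z_1,z_2)\in\bH^2$ consider
\[
u^\pm(z_1,z_2)=\pm\Bigl(\phi^\pm_{(z_1\eta_A,z_2\eta_Y)}(\iota_*\mcO_W)-\frac g\pi\arg(-z_1)-\frac d\pi\arg(-z_2)\Bigr).
\]
These functions are bounded by Lemma \ref{est} (4), and separately subharmonic by Lemma \ref{lag} (1).

Let $t=(t_1\eta_A,t_2\eta_Y)$ be real with no integer coordinate, and with $|t_1|,|t_2|$ larger than a suitable constant. The line bundles defining $\mcB_t$ are then sufficiently ample or anti-ample on each of $A$ and $Y$. By the index theorem on $A$, Kempf vanishing and Serre duality, $\iota_*\mcO_W[l]\in\mcB_t$. Here $l$ is the sum of $g$ if $t_1>0$ and of $d$ if $t_2>0$. By Lemma \ref{est} (1), $u^\pm$ tends to $0$ at $(t_1,t_2)$. Poisson's formula in both variables therefore gives
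\[
u^\pm\le C(1/\Im z_1+1/\Im z_2).
\]
Take $(z_1,z_2)=(m^2z,pz)$.

(3) By (2), the mass and phases of $\mcO_{X'}$ are bounded at $\zeta=i\eta$. Now use (a) and the Lipschitz bounds.
\end{proof}

\subsection{Conclusion}\label{concl}
Choose an ultrafilter on the countable set of closed points of $\operatorname{Spec}R$ which contains all non-empty open subsets. The words \emph{almost all} refer to it; note that $p\to\infty$ along it. The ultraproduct of the fields $k_s$ is an algebraically closed field of the cardinality of the continuum containing $R$. We identify it with $\bC$ over $R$.

Let $\mathcal D$ be the ultraproduct of the triangulated categories $D^b(X'_s)$. Its objects are families $(E_s)$, and its morphisms are families of morphisms, up to equality for almost all $s$. An object of $D^b(X'_\bC)$ is defined over a finitely generated $R$-algebra in $\bC$, and this algebra maps to almost all $k_s$. Specialization thus gives an exact functor $D^b(X'_\bC)\to\mathcal D$. It is fully faithful by cohomology and base change.

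\begin{lem}\label{bounded}
If the $E_s$ have bounded mass and phases for $\tau_\zeta$, then $(E_s)$ lies in the essential image of this functor.
\end{lem}

\begin{proof}
The image is a thick subcategory, since $D^b(X'_\bC)$ is idempotent complete. The bundles $P_s$ of Proposition \ref{uniform} (1) define a point of $\Pic^0(A)(\bC)$. So we may assume that $\RHom(\mcG_s,E_s)$ has bounded dimension and degrees.

The sheaf $\mcO_\Delta$ is obtained from $\mcG^\vee\boxtimes\mcG$ by finitely many shifts, cones and summands, and this construction spreads out. Apply the corresponding integral functors to $E_s$. We obtain $(E_s)$ by the same finite construction from $(\RHom(\mcG_s,E_s)\otimes\mcG_s)$, which lies in the image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\zeta\in\bH^r$, declare $E\in D^b(X'_\bC)$ to be semistable of phase $\phi$ if almost all $E_s$ are $\tau_\zeta$-semistable of phase $\phi$.

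Let $E$ be arbitrary. It is generated by $\mcG$, so the $E_s$ have bounded mass and phases by Proposition \ref{uniform} (3). By Proposition \ref{uniform} (1), masses of non-zero objects are bounded away from zero. So the number of HN factors of $E_s$ is bounded, and hence the same for almost all $s$. By Lemma \ref{bounded}, these factors come from objects over $\bC$. Their charges, and hence their bounded phases, are then the same for almost all $s$. By full faithfulness we get an HN filtration of $E$.

For $G\in D^b(X'_\bC)$ and $E$ semistable, Proposition \ref{uniform} (1) gives
\[
|\chi(G,E)|=|\chi(G,E\otimes P)|\le C_G|Z_\zeta(E)|.
\]
As observed in \cite{che26}, this is the full support property. We have constructed stability conditions $\sigma_\zeta$ with charges $Z_\zeta$.

The errors $O(1/p)$ vanish in the limit. Thus the Lipschitz bounds show that $\sigma_\zeta$ is continuous in $\zeta$. The symmetries (a) and (b) hold for it, skyscraper sheaves are semistable of phase $0$, and $\mcO_{X'}$ is $\sigma_{z\eta}$-semistable. The fibers of $\zeta\mapsto\zeta h$ are convex and $Z_\zeta$ is constant on them, so $\sigma_\zeta$ depends only on the class $\zeta h$. Taking $\zeta h=B+zH$ and using (a), we obtain Conjecture \ref{conj} for $X'$.

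Let $S\subset\mcO_x$ be a stable subobject of phase $0$ at some $\zeta$. Nearby, $S$ remains stable of phase at most $0$. By the open mapping theorem, $Z_\zeta(S)$ is constant. Since $\td(X')$ is a polynomial in the $h_j$, we get $Z_\zeta(S)=\chi(S)\in\bZ$. As $0<Z_\zeta(S)\le Z_\zeta(\mcO_x)=1$, we have $S=\mcO_x$.

Finally, the stability conditions with $\zeta h=B+zH$ are $\Gamma$-invariant by (b). They descend to $X$ by Proposition \ref{induce} (2). Continuity, the semistability assertions and the full support property pass to $X$. A subobject of a skyscraper sheaf pulls back to a $\Gamma$-invariant partial sum of the skyscraper sheaves in an orbit. So skyscraper sheaves on $X$ are stable.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{neg}

Let $X=\LG(3,6)$, let $U$ be the tautological subbundle, and let $h=c_1(U^*)$. Then $\Pic X=\bZ h$ and $K_X=-4h$. Changing $(H,B)$ only reparametrizes $\bH$, so we take $H=B=h/2$. Throughout this section we assume Conjecture \ref{conj}, and we use the notation of Theorem \ref{red}.

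\subsection{Numerical preparations}
By \cite{sam01} and Serre duality,
\begin{equation}\label{collection}
U^*(-2),\ \mcO(-1),\ U^*(-1),\ \mcO,\ U^*,\ \mcO(1),\ U^*(1),\ \mcO(2)
\end{equation}
is a full exceptional collection. In particular
\begin{equation}\label{orth}
\RHom(U^*,\mcO(k))=0\quad(k=-1,0),\qquad \RHom(\mcO(k),U^*)=0\quad(1\le k\le4).
\end{equation}

We have $h^6=16$ and $c_3(U^*)h^3=2$. The sequence $0\to U\to\mcO^6\to U^*\to0$ shows that $\ch_{2j}(U^*)=0$ for $j>0$. By Newton's identities, the numbers $j!\,h^{6-j}\ch_j(U^*)$ are $48,16,0,-2,0,1,0$. Equivalently,
\begin{equation}\label{pairing}
\pr{\mcO(k)}{g}=g(2k-1),\qquad
\pr{U^*(k)}{g}=4g(2k)+\tfrac12g'''(2k)-g(2k+1).
\end{equation}

The class $e^{-2h}\td(X)$ lies in $\bigoplus H^{4j}(X,\bQ)$, which is spanned by powers of $h$. So Weyl's dimension formula for $\chi(\mcO(l))$ gives, for every object $S$,
\begin{equation}\label{chi}
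\chi(\mcO(k),S)=\tfrac1{2880}\pr{S}{G(x-2k+5)},\qquad G(x)=x^2(x^2-1)(x^2-4).
\end{equation}
The polynomials $G(x\pm1)$ and $G(x\pm3)$ span the same space $I$ as
\[
x^5-x,\qquad x^3+2x,\qquad x^4+8x^2+3,\qquad x^6+10x^4-11x^2.
\]
Hence $x^4,x^5,x^6$ form a basis of the polynomials of degree at most $6$ modulo $I$.

\begin{lem}\label{ident}
If $S$ is $\sigma_F$-stable and $\pr{S}{-}=c\pr{\mcO(k)}{-}$, then $S$ is a shift of $\mcO(k)$.
\end{lem}

\begin{proof}
By Theorem \ref{red} (3), after a shift $S$ is semistable of the same phase as $\mcO(k)$ throughout the family, and $c>0$. Take $\sigma_z$ with $z$ near $2k-5$. Both $\mcO(k)$ and $\mcO(k-4)[6]$ have phase near $0$. So $\Hom(\mcO(k),S[l])=0$ for $l\ne0$, by Serre duality. By (\ref{chi}), $\chi(\mcO(k),S)=c>0$. Hence there is a non-zero map $\mcO(k)\to S$. It is an isomorphism, as both objects are $\sigma_F$-stable of the same phase.
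\end{proof}

\begin{lem}\label{factors}
Let $f$ have six distinct zeros in $(-3,3)$, of which at least five are less than $1$ and at least five are greater than $-1$. If a shift of $U^*$ lies in $\mcP_f(0)$, then each of its stable factors $S$ satisfies $\pr{S}{I}=0$.
\end{lem}

\begin{proof}
Let $1\le k\le4$. At least five zeros lie in $(2k-9,2k-1)$. So at least five integers lie strictly between the phases of $\mcO(k-4)$ and $\mcO(k)$. Therefore the interval $[\phi(\mcO(k)),\phi(\mcO(k-4))+6]$ contains at most one integer. By Serre duality, $\RHom(\mcO(k),-)$ is concentrated in one degree on $\mcP_f(0)$, and so it is exact there. It vanishes on $U^*$ by (\ref{orth}), hence on $S$. Now apply (\ref{chi}).
\end{proof}

\subsection{Stability of the dual tautological bundle}
Consider the polynomials
\begin{align*}
g_0&=\tfrac1{1440}(x^2-1)(x^2-9)(x^2-40),& g_1&=\tfrac1{48}x(x^2-1)(x^2-15),\\
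g_2&=\tfrac1{24}(x^2-1)(x^4-20x^2+6),& g_3&=\tfrac1{12}x(x^2-1)(3x^2-1).
\end{align*}
They pair to zero with $\mcO$ and $\mcO(1)$. By (\ref{pairing}), their pairings with the other members of (\ref{collection}) are as follows.
\[
\begin{array}{c|rrrrrr}
&U^*(-2)&\mcO(-1)&U^*(-1)&U^*&U^*(1)&\mcO(2)\\ \hline
g_0&-8&0&2&-1&1&0\\
g_1&1&3&7&-1&-1&-3\\
g_2&-232&-31&-28&-1&1&-31\\
g_3&-769&-52&7&-1&-1&52
\end{array}
\]
Thus $\pr{-}{g_j}$ is integer valued, and it takes the value $-1$ on $U^*$.

Suppose that a shift of $U^*$ lies in $\mcP_{g_j}(0,1)$. Each of its stable factors has a positive integer as the imaginary part of its charge, and these integers sum to $1$. So $U^*$ is $\sigma_{g+ig_j}$-stable for all $g\in C_{g_j}$. Multiplying the charge by $i$, we obtain:
\begin{itemize}
\item[$(*)$] If $f$ interlaces $g_j$, then a shift of $U^*$ lies in $\mcP_f(0,1)$ when $\pr{U^*}{f}\ne0$, and is a simple object of $\mcP_f(0)$ when $\pr{U^*}{f}=0$.
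\end{itemize}

\begin{prop}\label{chain}
For $j=0,1,2,3$, a shift of $U^*$ lies in $\mcP_{g_j}(0,1)$.
\end{prop}

\begin{proof}
We first recall that there is a linear resolution
\begin{equation}\label{left}
\cdots\to\mcO(-2)^{b_2}\to\mcO(-1)^{b_1}\to\mcO^6\to U^*\to0.
\end{equation}
Indeed, $\bigoplus_{a,b\ge0}H^0(\Sym^bU^*(a))$ is the section ring of two nef line bundles on a flag variety, so it is Koszul \cite[Theorem 3.5.3]{bk05}. Let $R_0$ and $R_1$ be its parts with $b=0$ and $b=1$. The part $b=1$ of the linear resolution of $\bC$ identifies $R_1\otimes^{\mathbf L}_{R_0}\bC$ with a linear complex of free $R_0$-modules. Tensoring once more with $\bC$ shows that $\mathrm{Tor}^{R_0}_l(R_1,\bC)$ lies in degree $l$. This gives (\ref{left}). Dualizing the resulting resolution of $U$ gives
\begin{equation}\label{right}
0\to U^*\to\mcO(1)^{b_1}\to\mcO(2)^{b_2}\to\cdots.
\end{equation}
The bundle $U^*$ is a direct summand of a long enough truncation of either resolution.

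\emph{The case $j=0$.} The zeros of $g_0$ are $\pm1,\pm3,\pm\sqrt{40}$. Normalize phases by an integer so that $\theta(-1)=0$. Then $\theta(-3)=-1$, $\theta(-5)>-2$ and $\theta>-3$. So $\mcO(-l)[l]$ has phase $0$ for $l=0,1$, and positive phase for $l\ge2$. By (\ref{left}), $\phi^-(U^*)\ge0$. A stable quotient of phase $0$ would receive a non-zero map from $\mcO$ or $\mcO(-1)[1]$, and so be isomorphic to one of them. This contradicts (\ref{orth}).

In the same way, $\mcO(l+1)[-l]$ has phase $1$ for $l=0,1$, and phase less than $1$ for $l\ge2$. So (\ref{right}) and (\ref{orth}) give $\phi^+(U^*)<1$.

\emph{From $j-1$ to $j$.} The squares of the zeros of $g_0,\dots,g_3$ are
\[
\{1,9,40\},\quad\{0,1,15,\infty\},\quad\{10-\sqrt{94},\,1,\,10+\sqrt{94}\},\quad\{0,\tfrac13,1,\infty\},
\]
and $10-\sqrt{94}<\frac13$. Let $\Omega$ be the convex set of real polynomials in a small ball around $g_j$ whose zeros near $\pm1$ lie outside $[-1,1]$. Every $f\in\Omega$ interlaces $g_{j-1}$. By $(*)$, a fixed shift $E$ of $U^*$ lies in $\mcP_f(0,1)$ for all $f\in\Omega$. Fix $g\in C_{g_j}$ and let $f\to g_j$. Then the phases of $E$ for $\sigma_{g+ig_j}$ lie in $[0,1]$.

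Suppose that $E$ has a stable quotient $S$ of phase $0$, or a stable subobject $S$ of phase $1$. For $f\in\Omega$ near $g_j$, the object $S$ is still $\sigma_{g+if}$-stable. The non-zero map from or to $E$ forces its phase into $(0,1)$. So $\pr{S}{-}$ is non-negative on the tangent cone of $\Omega$ at $g_j$. This cone contains all multiples of $x^2-1$, as well as $-g_j/(x-1)$ and $g_j/(x+1)$. Thus $\pr{S}{-}$ is a linear combination of the evaluations at $\pm1$, and
\[
\pr{S}{g_j/(x-1)}\le0\le\pr{S}{g_j/(x+1)}.
\]
If $S$ has phase $0$, then (\ref{bg}) makes the left side zero. So $\pr{S}{-}$ is a multiple of evaluation at $-1$, and $S$ is a shift of $\mcO$ by Lemma \ref{ident}. If $S$ has phase $1$, then (\ref{bg}) for $S[-1]$ makes the right side zero, and $S$ is a shift of $\mcO(1)$. Both cases contradict (\ref{orth}).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{counter}]
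We move through monic sextics $f$ with distinct real zeros and $\pr{U^*}{f}=0$, using the stability conditions $\sigma_{f'+if}$. On each of two connected sets of such $f$, we show that semistability of $U^*$ implies its stability. Since the first condition is closed and the second is open, stability then propagates over the whole set.

\emph{Step 1.} For small $\epsilon>0$ and $2\epsilon\le a\le\frac12$, put
\[
f=(x^2-\epsilon)(x^2-a)(x^2-b),\qquad\text{where }(1-\epsilon)(1-a)(b-1)=4\epsilon ab.
\]
Then $\pr{U^*}{f}=0$ by (\ref{pairing}), and $1<b=1+O(\epsilon)$. For $a=\frac12$ the polynomial $f$ interlaces $g_3$. So $U^*$ is stable there, by Proposition \ref{chain} and $(*)$.

Suppose that a shift $E$ of $U^*$ lies in $\mcP_f(0)$ for some $a$. Modulo $I$ we have $x^5\equiv x$ and $x^3\equiv-2x$, so $f'$ is congruent to a positive multiple of $x$. By Lemma \ref{factors}, every stable factor $S$ has $\pr{S}{x}>0$. These numbers are integers, and $\pr{U^*}{x}=-1$. So $E$ is stable, and it is an odd shift of $U^*$. Hence $E$ is stable for all $a$, and
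\begin{equation}\label{E}
\pr{E}{g}=g(1)-4g(0)-\tfrac12g'''(0).
\end{equation}

\emph{Step 2.} For small $\delta>0$, consider the convex set of tuples
\[
-1-\delta<t_1<t_2<\dots<t_5,\qquad |t_2|,\dots,|t_5|<\delta.
\]
Put $q=\prod(x-t_l)$. Both $\pr{E}{q}$ and $\pr{E}{xq}$ equal $1-t_1+O(\delta)$. So there is a unique $t_6=1+O(\delta)$ such that $f=(x-t_6)q$ satisfies $\pr{E}{f}=0$. If $\epsilon$ is small compared with $\delta$, this family contains the polynomial of Step 1 with $a=2\epsilon$.

Suppose that $E\in\mcP_f(0)$, and let $S$ be a stable factor. Up to $O(\delta)$, the polynomials $f,f_{t_1},f_{t_6}$ are
\[
x^4(x-t_1)(x-1),\qquad x^4(x-1),\qquad x^4(x-t_1).
\]
So they form a basis modulo $I$, uniformly in the parameters. Applying (\ref{bg}) to all stable factors gives
\[
\pr{S}{f}=0,\qquad 0\le\pr{S}{f_{t_1}}\le\pr{E}{f_{t_1}}=O(\delta),\qquad 0\le\pr{S}{f_{t_6}}\le\pr{E}{f_{t_6}}.
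\]
By Lemma \ref{factors}, $\pr{S}{-}$ is therefore within $O(\delta)$ of the segment joining $0$ to $\pr{E}{-}$. The functionals of objects form a lattice. Hence, for $\delta$ small, $\pr{S}{-}$ lies on this segment. Since $\pr{S}{x}\in\bZ$ and $\pr{E}{x}=1$, we conclude that $S=E$. Thus $E\in\mcP_f(0)$ for every $f$ in this family.

\emph{Step 3.} Let $t_1,\dots,t_5$ all tend to a small $t\in(0,\delta)$. By (\ref{E}), the limit of $t_6$ satisfies
\[
(1-t)^5(1-t_6)-4t^5t_6+30t^2(t+t_6)=0,
\]
so $t_6=1+O(t^2)$. The limit of $\pr{E}{f_{t_1}}$ is
\[
\pr{E}{(x-t)^4(x-t_6)}=(1-t)^4(1-t_6)+4t^4t_6-18t^2-12tt_6=-12t+O(t^2).
\]
This is negative for small $t$, which contradicts (\ref{bg}).
\end{proof}

\begin{thebibliography}{BMSZ17}

\bibitem[BMS16]{bms16} A. Bayer, E. Macr\`i, P. Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi-Yau threefolds}, Invent. Math. 206 (2016).

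\bibitem[BMT14]{bmt14} A. Bayer, E. Macr\`i, Y. Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov-Gieseker type inequalities}, J. Algebraic Geom. 23 (2014).

\bibitem[BMSZ17]{bmsz17} M. Bernardara, E. Macr\`i, B. Schmidt, X. Zhao, \emph{Bridgeland stability conditions on Fano threefolds}, \'Epijournal G\'eom. Alg\'ebrique 1 (2017).

\bibitem[Bri07]{bri07} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem[Bri08]{bri08} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[BK05]{bk05} M. Brion, S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[CP91]{cp91} F. Campana, T. Peternell, \emph{Projective manifolds whose tangent bundles are numerically effective}, Math. Ann. 289 (1991).

\bibitem[Cao19]{cao19} J. Cao, \emph{Albanese maps of projective manifolds with nef anticanonical bundles}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

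\bibitem[Che26]{che26} Y. Cheng, \emph{A remark on the full support property}, arXiv:2608.14540.

\bibitem[CF26]{cf26} Y. Cheng, S. Feyzbakhsh, \emph{Stability conditions on threefolds}, arXiv:2607.04788.

\bibitem[DPS94]{dps94} J.-P. Demailly, T. Peternell, M. Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).

\bibitem[Ike21]{ike21} A. Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021).

\bibitem[Jan03]{jan03} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Kan17]{kan17} A. Kanemitsu, \emph{Fano 5-folds with nef tangent bundles}, Math. Res. Lett. 24 (2017).

\bibitem[Kos18]{kos18} N. Koseki, \emph{Stability conditions on threefolds with nef tangent bundles}, arXiv:1811.03267.

\bibitem[Li25]{li25} C. Li, \emph{A real reduction of the manifold of Bridgeland stability conditions}, arXiv:2506.21995.

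\bibitem[Li26]{li26} C. Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.

\bibitem[LLL+26]{lll26} C. Li, Zh. Liu, Zi. Liu, E. Macr\`i, A. Perry, P. Stellari, X. Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.

\bibitem[LLPZ26]{llpz26} C. Li, Zh. Liu, A. Perry, X. Zhao, \emph{Generalized Bogomolov-Gieseker inequalities via Frobenius}, arXiv:2610.18595.

\bibitem[Liu21]{liu21} Y. Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. 770 (2021).

\bibitem[Pol07]{pol07} A. Polishchuk, \emph{Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007).

\bibitem[Sam01]{sam01} A. Samokhin, \emph{The derived category of coherent sheaves on $LG_3^{\mathbf C}$}, Russian Math. Surveys 56 (2001).

\bibitem[Sam10]{sam10} A. Samokhin, \emph{A vanishing theorem for differential operators in positive characteristic}, Transform. Groups 15 (2010).

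\bibitem[Sch17]{sch17} B. Schmidt, \emph{Counterexample to the generalized Bogomolov-Gieseker inequality for threefolds}, Int. Math. Res. Not. (2017).

\bibitem[Sun08]{sun08} X. Sun, \emph{Direct images of bundles under Frobenius morphism}, Invent. Math. 173 (2008).

\bibitem[Wan22]{wan22} J. Wang, \emph{Structure of projective varieties with nef anticanonical divisors: the case of log terminal singularities}, Math. Ann. 384 (2022).

\end{thebibliography}

\end{document}
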